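\documentclass[10pt,oneside,reqno]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[linktocpage=true]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Conj}{Conj}
\DeclareMathOperator{\st}{st}

\title{Uniform trace separation for graph products and special groups}
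\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
A group is uniformly trace separable if characters of bounded degree distinguish all of its conjugacy classes. We prove that a graph product of finitely generated groups has this property exactly when its vertex groups do. We also prove that every compact special group, every cubulated hyperbolic group, and the fundamental group of every orientable finite-volume hyperbolic \(3\)-manifold embeds in some \(\SU(n)\) so that two elements are conjugate if and only if their traces are equal. All these groups therefore have polynomial conjugacy separability growth. The proof recovers a conjugacy class from counts of patterns of bounded size and obtains these counts as leading coefficients of traces in a fixed dimension.
\end{abstract}

\maketitle

\section{Introduction}

In this paper graphs are finite, and representations are finite-dimensional and complex unless stated otherwise. We write \(g\sim g'\) if \(g\) and \(g'\) are conjugate.

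Safonkin \cite{Saf26} calls an algebra \(A\) \emph{trace-RFD} if its representations separate the elements of \(A\) and their traces separate the elements of the cocenter \(A_\natural=A/[A,A]\). He proves that a free product is trace-RFD if and only if both factors are. For a finitely generated group \(G\), the algebra \(\C[G]\) is trace-RFD exactly when \(G\) is conjugacy separable, that is, when any two non-conjugate elements remain non-conjugate in some finite quotient \cite[Proposition~3.1]{BL83}, \cite[Proposition~3.4]{Saf26}.

The dimensions of the representations in \cite{Saf26} grow with the length of the element to be detected. For general elements of the cocenter this cannot be avoided, since the traces of a fixed dimension satisfy linear relations; see, for instance, \cite{DK26}. The situation may be different if one only wants to tell two conjugacy classes apart.

\begin{definition}
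A group \(G\) is \emph{uniformly trace separable} if there is an integer \(n\) such that, for all non-conjugate \(g,g'\in G\), some representation \(\rho\) of dimension at most \(n\) satisfies \(\tr\rho(g)\neq\tr\rho(g')\).
\end{definition}

This is the uniform property~(D) of Lawton, Louder and McReynolds \cite{LLM17}. Their stronger property~(A) asks for a single representation \(G\to\SL_n(\C)\) whose character separates all conjugacy classes. For a nonabelian free group one cannot take \(n=2\), by a theorem of Horowitz \cite{Hor72}, and \cite[Conjecture~1]{LLM17} predicts that no \(n\) works.

These properties govern the efficiency of conjugacy separability. Given a finite generating set of \(G\), let \(\Conj_G(\ell)\) be the least integer such that any two non-conjugate elements of length at most \(\ell\) remain non-conjugate in a quotient of order at most \(\Conj_G(\ell)\). Conjugacy separability is known for right-angled Artin groups and their virtual retracts \cite{Min12}, graph products of conjugacy separable groups \cite{Fer16}, compact orientable \(3\)-manifold groups \cite{HWZ13}, and virtually compact special hyperbolic groups \cite{MZ16}. Much less is known about \(\Conj_G\). The upper bound in \cite{LLM17} for free and surface groups is of the form \(\ell^{O(\ell^2)}\). The survey \cite[Section~4]{DFP22} asks for bounds for right-angled Artin groups and their subgroups of finite index, and records that no effective bounds were known for \(3\)-manifold groups.

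A group is \emph{compact special} if it is the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW08}; we use the convention under which such groups embed in right-angled Artin groups. A group has \emph{unique roots} if \(g^m=h^m\) with \(m\geq1\) implies \(g=h\). Our main result is the following.

\begin{theorem}\label{thm_main}
Let \(G\) be a virtually compact special group that is word-hyperbolic or has unique roots. Then there is a representation \(\rho\colon G\to\SU(n)\) such that, for all \(g,g'\in G\),
\[
    g\sim g'\quad\Longleftrightarrow\quad\tr\rho(g)=\tr\rho(g').
\]
The same holds if \(G\) is a graph product of finite groups.
\end{theorem}

Thus \(G\) embeds in a compact Lie group in which no two of its conjugacy classes merge. The existence of faithful unitary representations of virtually special groups was observed by Agol \cite{Ago18}.

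\begin{corollary}\label{cor_examples}
The conclusion of Theorem~\ref{thm_main} holds for
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=6ex]
    \item right-angled Artin groups, right-angled Coxeter groups, and compact special groups;
    \item word-hyperbolic groups acting properly and cocompactly on \(\mathrm{CAT}(0)\) cube complexes;
    \item fundamental groups of orientable hyperbolic \(3\)-manifolds of finite volume.
\end{enumerate}
\end{corollary}

In particular, \cite[Conjecture~1]{LLM17} is false. The construction behind Theorem~\ref{thm_main} applies to arbitrary vertex groups. It gives a uniform version, for groups, of the free product theorem of \cite{Saf26}.

\begin{theorem}\label{thm_graph_product}
A graph product of finitely generated groups is uniformly trace separable if and only if every vertex group is. In particular, this applies to free products.
\end{theorem}

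The link between traces and finite quotients found in \cite{LLM17} then yields polynomial bounds.

\begin{corollary}\label{cor_polynomial}
Let \(G\) be a group as in Theorem~\ref{thm_main}, or a graph product of finitely generated uniformly trace separable groups. Then \(\Conj_G(\ell)=O(\ell^d)\) for some \(d\).
\end{corollary}

We do not optimize \(n\). In particular, we do not decide whether \(\SL_3\)-traces separate the conjugacy classes of a free group. Removing the extra hypothesis from the first part of Theorem~\ref{thm_main} would show that all virtually compact special groups are conjugacy separable, a question raised in \cite{MZ16} that we leave open.

The proofs use several earlier ideas. Conjugating representations of the factors by diagonal matrices and extracting a top coefficient of the trace is the method of \cite[Proposition~3.3]{Saf26}. Here the representations are local operators on a tensor product, modelled on the asynchronous automata of Zielonka \cite{Zie87}. Their dimension is bounded because a rational function on a finite cyclic group is determined up to translation by its autocorrelations of order at most six, a theorem of Gr\"unbaum--Moore \cite{GM95} and Pebody \cite{Peb04}. To handle subgroups of finite index we combine Minasyan's commuting retractions \cite{Min12} with a form of the canonical completion of \cite{HW08}; compare \cite{She23}. Studying an element of a finite extension through one of its powers follows \cite{CZ10}.

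\section{Conjugacy classes of graph products}\label{sec_classes}

Let \(\Gamma\) be a simple graph with vertex set \(I\), and let \((G_x)_{x\in I}\) be groups. The \emph{graph product} \(G_I\) is the quotient of the free product of the \(G_x\) by the relations \([G_x,G_y]=1\) for adjacent \(x,y\). For \(S\subseteq I\), killing the groups \(G_x\) with \(x\notin S\) defines a retraction \(r_S\) of \(G_I\) onto the graph product \(G_S\). One has \(r_Sr_T=r_{S\cap T}\). We write \(r_x:=r_{\{x\}}\).

A \emph{wire} is a set \(\{x,y\}\subseteq I\) with \(x\) not adjacent to \(y\). We allow \(x=y\), so every singleton is a wire. A set \(S\subseteq I\) is \emph{irreducible} if it is connected by the wires that it contains. Every \(S\) is the disjoint union of its irreducible components, and the groups attached to different components commute.

A \emph{word} is a product \(w=g_1\cdots g_L\) with \(g_p\in G_{x_p}\setminus\{1\}\). We call \(g_p\) the \emph{syllable} and \(x_p\) the \emph{letter} at position \(p\), and we extend both sequences \(L\)-periodically to all \(p\in\Z\). The \emph{support} of \(w\) is its set of letters, and \(L_x\) is the number of occurrences of \(x\) in one period. The word is \emph{taut} if between any two positions of \(\Z\) with the same letter \(x\) there is a position whose letter is neither equal nor adjacent to \(x\).

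\begin{lemma}\label{lemma_normal_form}
Every element of \(G_I\) is conjugate to a word \(w=w_1\cdots w_k\) with the following properties. The supports \(S_i\) of the \(w_i\) are the irreducible components of the support of \(w\). If \(|S_i|=1\), then \(w_i\) is a single syllable, and otherwise \(w_i\) is taut.
\end{lemma}

\begin{proof}
Take a shortest word in the conjugacy class. Suppose that \(p<q\) are consecutive occurrences of a letter \(x\) and that all letters between them are adjacent to \(x\). If \(q<p+L\), then after a cyclic shift we can merge \(g_p\) with \(g_q\) and obtain a shorter word. Hence \(q=p+L\), so \(x\) occurs once in a period and forms a component by itself. It remains to sort the syllables by components.
\end{proof}

The next lemma is the theorem of \cite{GM95,Peb04} mentioned above. We include a proof for completeness.

\begin{lemma}\label{lemma_autocorrelation}
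Let \(F,F'\colon\Z/n\to\Q\). Suppose that
\[
    \sum_{k\in\Z/n}F(k+k_1)\cdots F(k+k_j)=\sum_{k\in\Z/n}F'(k+k_1)\cdots F'(k+k_j)
\]
for \(1\leq j\leq6\) and all \(k_1,\ldots,k_j\). Then \(F'\) is a translate of \(F\).
\end{lemma}

\begin{proof}
Let \(\zeta\) be a primitive \(n\)-th root of unity and put \(\widehat F(s):=\sum_kF(k)\zeta^{ks}\). The Fourier transform of the hypothesis says that \(\prod_{i=1}^j\widehat F(s_i)=\prod_{i=1}^j\widehat{F'}(s_i)\) whenever \(j\leq6\) and \(\sum_is_i=0\). The case \(j=2\) shows that \(\widehat F\) and \(\widehat{F'}\) have the same support \(\Sigma=-\Sigma\), and that the function \(\lambda:=\widehat{F'}/\widehat F\) on \(\Sigma\) satisfies \(\lambda(-s)=\lambda(s)^{-1}\). Thus, for elements of \(\Sigma\),
\begin{equation}\label{f_relations}
    \sum_{i=1}^as_i=\sum_{i=1}^bs_i'\quad\text{and}\quad a+b\leq6
    \qquad\Longrightarrow\qquad
    \prod_{i=1}^a\lambda(s_i)=\prod_{i=1}^b\lambda(s_i').
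\end{equation}
Since \(F\) is rational, Galois conjugation shows that \(\Sigma\) is invariant under \((\Z/n)^\times\). Hence \(\Sigma\) is the union of the sets of generators of certain subgroups \(C\subseteq\Z/n\).

Fix such a subgroup. By the Chinese remainder theorem, the sums of two generators of \(C\) are exactly the elements of \(2C\). By \eqref{f_relations}, the rule \(\lambda_C(s+s'):=\lambda(s)\lambda(s')\), for generators \(s,s'\), defines a character of \(2C\). If \(|C|\) is odd, then \(2C=C\), and \(\lambda_C=\lambda\) on the generators by \eqref{f_relations}. If \(|C|\) is even, fix a generator \(u\). As \(\lambda_C(2u)=\lambda(u)^2\), we can extend \(\lambda_C\) to a character of \(C\) with \(\lambda_C(u)=\lambda(u)\). Again \(\lambda_C(s)=\lambda_C(s+u)/\lambda(u)=\lambda(s)\) for every generator \(s\).

Every element of \(C\) is a sum of two or three generators, so \eqref{f_relations} shows that \(\lambda_C\) and \(\lambda_{C'}\) agree on \(C\cap C'\). Writing \(\lambda_C(s)=\zeta^{k_Cs}\), we obtain \(k_C\equiv k_{C'}\) modulo \(\gcd(|C|,|C'|)\). There is therefore an integer \(k\) with \(k\equiv k_C\pmod{|C|}\) for every \(C\). Then \(\widehat{F'}(s)=\zeta^{ks}\widehat F(s)\) for all \(s\).
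\end{proof}

A \emph{colouring} for two words \(w,w'\) is a collection of functions \(f_x\colon G_x\to\Q\) such that \(f_x(1)=0\) and \(f_x\) takes distinct nonzero values on the distinct syllables of \(w\) and \(w'\) lying in \(G_x\). The \emph{colour} of a position is \(c(p):=f_{x_p}(g_p)\). Objects attached to \(w'\) carry a prime.

For the rest of this section, \(I\) is irreducible, \(w\) and \(w'\) have support \(I\), and a colouring is fixed. For a wire \(e\), let \(P_e\subseteq\Z\) be the set of positions with letter in \(e\). For \(p,q\in P_e\), let \(d_e(p,q)\in\Z\) be the signed number of steps from \(p\) to \(q\) in the ordered set \(P_e\). If \(\{x_p,x_q\}\) is a wire, set \(d(p,q):=d_{\{x_p,x_q\}}(p,q)\).

A \emph{pattern} \(\tau\) of \emph{size} \(m\) is a directed graph on \(\{1,\ldots,m\}\), without loops or repeated arrows and connected as an undirected graph, with the following labels. Each vertex \(i\) carries a letter \(y_i\) and an integer exponent \(a_i\geq0\). Each arrow \(i\to j\) carries an integer \(d_{ij}\), and \(\{y_i,y_j\}\) is required to be a wire. The \emph{degree} of \(\tau\) is \(\sum_ia_i\). An \emph{occurrence} of \(\tau\) in \(w\) is a tuple \((p_1,\ldots,p_m)\in\Z^m\), possibly with repeated entries, such that
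\[
    x_{p_i}=y_i\quad\text{for every }i,\qquad d(p_i,p_j)=d_{ij}\quad\text{for every arrow }i\to j.
\]
Its \emph{weight} is \(\prod_ic(p_i)^{a_i}\). By connectedness, an occurrence is determined by \(p_1\). Let \(F_\tau(p)\) be the weight of the occurrence with \(p_1=p\), or zero if there is none, and put
\[
    \langle\tau,w\rangle:=\sum_{p=1}^LF_\tau(p),\qquad m_0:=6|I|+7.
\]

\begin{proposition}\label{prop_patterns}
If \(\langle\tau,w\rangle=\langle\tau,w'\rangle\) for every pattern \(\tau\) of size at most \(m_0\) and degree at most \(6\), then \(w\sim w'\).
\end{proposition}

\begin{proof}
The patterns of size \(1\) and degree \(0\) give \(L_x=L_x'\) for all \(x\), and hence \(L=L'\).

We first align the two words. Fix \(o\in I\). Let \(\mathcal T\) be the set of patterns with \(y_1=o\), size at most \(|I|+1\), and degree at most \(1\). Number the positions with letter \(o\) consecutively in each word. For \(\tau\in\mathcal T\), this makes \(F_\tau\) and \(F'_\tau\) functions on \(\Z/L_o\), and together they form a function on the disjoint union of two copies of \(\Z/L_o\). This union is finite. Hence some finite rational linear combination \((F,F')\) of the \((F_\tau,F'_\tau)\) separates every pair of points that is separated by some \(\tau\in\mathcal T\).

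Let \(\tau_1,\ldots,\tau_j\in\mathcal T\) and \(k_1,\ldots,k_j\in\Z\), where \(j\leq6\). Form a pattern \(\tau\) from the disjoint union of the \(\tau_i\) by adding a new first vertex, with letter \(o\) and exponent \(0\), and an arrow labelled \(k_i\) from it to the first vertex of each \(\tau_i\). Then \(\tau\) has size at most \(m_0\) and degree at most \(6\), and
\[
    \langle\tau,w\rangle=\sum_{k\in\Z/L_o}F_{\tau_1}(k+k_1)\cdots F_{\tau_j}(k+k_j).
\]
The same holds for \(w'\). By multilinearity, Lemma~\ref{lemma_autocorrelation} applies to \(F\) and \(F'\), so they have a common value. By the choice of \((F,F')\), there are positions \(b_o\) in \(w\) and \(b_o'\) in \(w'\), both with letter \(o\), such that
\begin{equation}\label{f_aligned}
    F_\tau(b_o)=F'_\tau(b_o')\qquad\text{for every }\tau\in\mathcal T.
\end{equation}

Next we match all positions. For each \(x\neq o\), choose a position \(b_x\) of \(w\) with letter \(x\). Given \(q\in\Z\), consider the tuple \(((b_x)_{x\in I},q)\), with \(b_o\) listed first. Let \(\tau_q\) be the pattern that records its letters and all defined values of \(d\) between its entries, with exponent \(1\) at the last vertex and \(0\) elsewhere. Since \(I\) is irreducible, \(\tau_q\) is connected, and so is its part on the first \(|I|\) vertices. We have \(\tau_q\in\mathcal T\) and \(F_{\tau_q}(b_o)=c(q)\neq0\). By \eqref{f_aligned}, \(\tau_q\) has an occurrence \(((b_x')_{x\in I},\phi(q))\) in \(w'\) starting at \(b_o'\), and the \(b_x'\) do not depend on \(q\). The positions \(q\) and \(\phi(q)\) have the same letter and colour, so \(g'_{\phi(q)}=g_q\).

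For every wire \(e=\{x,y\}\) and every \(q\in P_e\), one has
\[
    d_e(b_x,q)=d'_e(b_x',\phi(q)).
\]
Indeed, if \(x_q=y\), then this distance is recorded in \(\tau_q\). If \(x_q=x\), it is the sum of the recorded distances \(d(b_x,b_y)\) and \(d(b_y,q)\). Thus \(\phi\) restricts to an order isomorphism \(P_e\to P_e'\) for every wire \(e\). Applying this to singletons and using \(L_x=L_x'\), we see that \(\phi\) is a bijection of \(\Z\) with \(\phi(q+L)=\phi(q)+L\).

Finally we find a conjugating element. For a finite set \(A\subseteq\Z\), let \(w[A]\) be the product of the syllables \(g_q\), \(q\in A\), in increasing order. If \(\phi\) reverses the order of two positions, then their letters are adjacent and their syllables commute. Hence \(w[A]=w'[\phi(A)]\). Choose a multiple \(M\) of \(L\) such that \(\phi(q)\leq M\) for all \(q\leq0\), and set
\[
    A:=\{q>0:\phi(q)\leq M\},\qquad B:=\{q>0:\phi(q)\leq M+L\}.
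\]
These sets are finite, with \(B=\{1,\ldots,L\}\sqcup(A+L)\) and \(\phi(B)=\phi(A)\sqcup\{M+1,\ldots,M+L\}\). Therefore
\[
    w\cdot w[A]=w[B]=w'[\phi(B)]=w'[\phi(A)]\cdot w'=w[A]\cdot w'.\qedhere
\]
\end{proof}

\section{Traces of graph products}\label{sec_traces}

A \emph{function module} for a group \(H\) is a finite-dimensional space \(M\) of functions \(H\to\C\) that contains the constant function \(\mathbf 1\) and is invariant under the action \((\pi(g)f)(k):=f(kg)\). It carries the rank-one idempotent \(E\colon f\mapsto f(1)\mathbf 1\). The following lemma is a matrix-valued form of the degeneration used in \cite[Section~3]{Saf26}.

\begin{lemma}\label{lemma_degeneration}
Let \(M\) be a function module for \(H\), let \(Y\) be a finite-dimensional vector space, and let \(\varpi\in\End(Y)\) be an idempotent. Let \(T(g)=\sum_kf_k(g)T_k\) be a finite sum with \(f_k\in M\), \(f_k(1)=0\), and \(T_k=(1-\varpi)T_k\varpi\in\End(Y)\). Then there are \(h(t)\in\GL(Y\otimes M)\), \(t\in\C^\times\), such that for every \(g\in H\) the operator
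\[
    h(t)\bigl(1\otimes\pi(g)\bigr)h(t)^{-1}
\]
is a Laurent polynomial in \(t\) of degree at most \(2\), in which the coefficient of \(t^2\) is \(T(g)\otimes E\).
\end{lemma}

\begin{proof}
Define \(B_k\in\End(M)\) by \(B_kf:=f(1)f_k\). Then \(B_kB_l=0\), \(EB_k=0\), and \(E\pi(g)B_k=f_k(g)E\). Put \(B:=\sum_kT_k\otimes B_k\), so that \((1-B)^{-1}=1+B\). The orthogonal idempotents \(\Pi_+:=(1-\varpi)\otimes E\) and \(\Pi_-:=\varpi\otimes E\) satisfy \(\Pi_+B=0\) and \(\Pi_+(1\otimes\pi(g))\Pi_-=0\). Consequently
\[
    \Pi_+(1-B)\bigl(1\otimes\pi(g)\bigr)(1+B)\Pi_-=\Pi_+\bigl(1\otimes\pi(g)\bigr)B\,\Pi_-=T(g)\otimes E.
\]
Take \(h(t):=\bigl(t\Pi_++t^{-1}\Pi_-+1-\Pi_+-\Pi_-\bigr)(1-B)\).
\end{proof}

Until Corollary~\ref{cor_detection}, assume that \(I\) is irreducible and \(|I|\geq2\). Fix a function module \((M_x,\pi_x)\) for each \(G_x\), with idempotent \(E_x\). For a wire \(e\), let \(\C^e\) be the vector space with basis \(e\), and let \(U_e\) be a tensor product of \(m_0^2\) copies of \(\C^2\). Set
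\[
    U:=\bigotimes_eU_e,\qquad
    Y_x:=\bigotimes_{e\ni x}(\C^e\otimes U_e),\qquad
    V:=\bigotimes_e(\C^e\otimes U_e)\otimes\bigotimes_{x\in I}M_x.
\]
An operator on some of the tensor factors is extended by the identity on the others. For a tuple \(h=(h_x)\in\prod_x\GL(Y_x\otimes M_x)\), define
\begin{equation}\label{f_representation}
    \rho_h(g):=h_x\bigl(1\otimes\pi_x(g)\bigr)h_x^{-1}\in\GL(V)\qquad(g\in G_x).
\end{equation}
No wire contains two adjacent vertices, so adjacent vertex groups act on disjoint sets of factors. Hence \(\rho_h\) is a representation of \(G_I\). Its dimension depends only on \(\Gamma\) and on the dimensions of the \(M_x\).

\begin{lemma}\label{lemma_leading}
For each \(x\), let \(R_x\colon G_x\to\End\bigl(\bigotimes_{e\ni x}U_e\bigr)\) be a function whose matrix entries lie in \(M_x\) and vanish at \(1\). There is a tuple \(h(t)=(h_x(t_x))_{x\in I}\) with the following property. For every taut word \(w=g_1\cdots g_L\) with support \(I\), the trace \(\tr\rho_{h(t)}(w)\) is a Laurent polynomial of degree at most \(2L_x\) in each \(t_x\), and the coefficient of \(\prod_xt_x^{2L_x}\) is
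\begin{equation}\label{f_leading}
    \tr_U\bigl(R_{x_1}(g_1)\cdots R_{x_L}(g_L)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
In this proof and the next, we specify matrices by their action on row vectors, so that products are read from left to right. Let \(\Lambda_x\) be the matrix on \(\bigotimes_{e\ni x}\C^e\) that kills the basis vector \(\mathbf x:=x\otimes\cdots\otimes x\) and sends every other basis vector to \(\mathbf x\). Then \(\Lambda_x=(1-\varpi)\Lambda_x\varpi\), where \(\varpi\) is the coordinate projection onto \(\mathbf x\). Let \(h_x(t_x)\) be given by Lemma~\ref{lemma_degeneration} for \(T(g)=\Lambda_x\otimes R_x(g)\). The degree bound follows. The coefficient in question is the product of \eqref{f_leading}, the traces \(\tr E_x^{L_x}=1\), and the trace of \(\Lambda:=\Lambda_{x_1}\cdots\Lambda_{x_L}\) on \(\bigotimes_e\C^e\).

For \(p\in\Z\), let \(s_p\) be the basis vector whose \(e\)-component is the letter at the largest position of \(P_e\) not exceeding \(p\). Since every letter occurs in \(w\), the matrix \(\Lambda\) sends each basis vector to \(0\) or to \(s_L=s_0\). By tautness, for every \(p\) there is a wire containing \(x_p\) on which the component of \(s_{p-1}\) differs from \(x_p\). So \(\Lambda_{x_p}\) sends \(s_{p-1}\) to \(s_p\). Thus \(\Lambda\) fixes \(s_0\), and \(\tr\Lambda=1\).
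\end{proof}

We now choose the \(R_x\) so that \eqref{f_leading} counts the occurrences of a pattern. The distances \(d_{ij}\) will be stored in exponents of parameters. This is why the dimension does not depend on them.

\begin{proposition}\label{prop_detection}
Let \(w,w'\) be taut words with support \(I\). Suppose that they have a colouring such that \(f_x,f_x^2,\ldots,f_x^7\in M_x\) for all \(x\).
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=6ex]
    \item For every \(x\), the function \(h\mapsto\tr\rho_h(w)\) depends nontrivially on \(h_x\).
    \item If \(\rho_h(w)\) and \(\rho_h(w')\) have the same characteristic polynomial for every \(h\), then \(w\sim w'\).
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lemma_leading} with \(R_x(g)=f_x(g)\cdot1\). Then \eqref{f_leading} equals \(C\dim U\), where \(C:=\prod_{p=1}^Lc(p)\neq0\). So \(\tr\rho_{h(t)}(w)\) has degree exactly \(2L_x>0\) in \(t_x\). This proves~(i). Under the hypothesis of~(ii), it also shows that \(L_x=L_x'\) for all \(x\) and that \(C=C'\).

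Let \(\tau\) be a pattern of size \(m\leq m_0\) and degree at most \(6\). By Proposition~\ref{prop_patterns}, it suffices to prove that \(\langle\tau,w\rangle=\langle\tau,w'\rangle\). Assign to each arrow \(i\to j\) its own factor \(\C^2\) of \(U_{\{y_i,y_j\}}\). We call this factor the \emph{register} of the arrow, and its basis vectors \emph{on} and \emph{off}. Choose complex parameters \(z_{ij}\) for the arrows and \(\varepsilon_i\) for the vertices.

For \(x\in I\) and \(J\subseteq\{i:y_i=x\}\), let \(R_{x,J}\) be the tensor product of the following operators on the registers of the arrows \(i\to j\) with \(x\in\{y_i,y_j\}\):
\begin{itemize}[leftmargin=5ex]
    \item if \(j\in J\), send both basis vectors to \emph{off};
    \item if \(j\notin J\) and \(i\in J\), send both basis vectors to \(z_{ij}\) times \emph{on};
    \item if \(i,j\notin J\), fix \emph{off} and multiply \emph{on} by \(z_{ij}\).
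\end{itemize}
On all other factors \(R_{x,J}\) is the identity. Define
\[
    R_x(g):=f_x(g)\sum_{J\subseteq\{i\,:\,y_i=x\}}\Bigl(\prod_{i\in J}\varepsilon_if_x(g)^{a_i}\Bigr)R_{x,J}.
\]
The entries of \(R_x\) are linear combinations of \(f_x,\ldots,f_x^7\), so Lemma~\ref{lemma_leading} applies.

For \(\nu\geq1\), the words \(w^\nu\) and \((w')^\nu\) are taut, have the same letter counts, and have the same trace under every \(\rho_h\). Hence \eqref{f_leading} takes the same value on them for all values of the parameters. This is an identity of polynomials in the \(\varepsilon_i\) and \(z_{ij}\).

We compute the coefficient of \(\varepsilon_1\cdots\varepsilon_m\) for \(w^\nu\). A term contributing to it chooses, for each \(i\), the unique position \(p_i\in\Z/\nu L\) whose set \(J\) contains \(i\). Necessarily \(x_{p_i}=y_i\). Consider the register of an arrow \(i\to j\), and put \(e:=\{y_i,y_j\}\) and \(L_e:=\sum_{x\in e}L_x\). Only positions on the wire \(e\) act on this register. If \(p_i\neq p_j\), it is switched on at \(p_i\) and off at \(p_j\). If \(p_i=p_j\), it is only switched off. In both cases there is exactly one closed sequence of states. It collects a factor \(z_{ij}\) at each position of \(P_e\) in the cyclic interval \([p_i,p_j)\), which is empty if \(p_i=p_j\). The trace on the register is therefore \(z_{ij}^{\,\overline d(p_i,p_j)}\), where \(\overline d(p_i,p_j)\) is the least nonnegative residue of \(d(p_i,p_j)\) modulo \(\nu L_e\). So the coefficient of \(\varepsilon_1\cdots\varepsilon_m\) is
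\begin{equation}\label{f_generating}
    \kappa\,C^\nu
    \sum_{\substack{p_1,\ldots,p_m\in\Z/\nu L\\ x_{p_i}=y_i}}\;
    \prod_{i=1}^mc(p_i)^{a_i}\prod_{i\to j}z_{ij}^{\,\overline d(p_i,p_j)},
\end{equation}
where \(\kappa\) is the dimension of the tensor product of the unused factors of \(U\).

Let \(\Delta\geq1\) bound all \(|d_{ij}|\), and take \(\nu>\Delta(mL+1)\). In \eqref{f_generating}, consider the monomial in which each \(z_{ij}\) has exponent the residue of \(d_{ij}\) modulo the corresponding \(\nu L_e\). Every occurrence of \(\tau\), reduced modulo \(\nu L\), contributes to this monomial. Conversely, a contributing tuple can be lifted to \(\Z^m\) so that \(d(p_i,p_j)=d_{ij}\) along a spanning tree of \(\tau\). A step along a wire moves a position by at most \(L\), so \(|d(p_i,p_j)|\leq|p_i-p_j|\leq m\Delta L\) for every arrow. By the choice of \(\nu\), the congruences on the remaining arrows are equalities, and the lift is an occurrence. It is unique up to translation by \(\nu L\Z\).

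The coefficient of this monomial is thus \(\kappa C^\nu\nu\langle\tau,w\rangle\). For \(w'\), the coefficient of the same monomial is \(\kappa C^\nu\nu\langle\tau,w'\rangle\). Hence \(\langle\tau,w\rangle=\langle\tau,w'\rangle\).
\end{proof}

Now let \(\Gamma\) be arbitrary, with a function module \(M_x\) for each vertex group. For an irreducible set \(S\subseteq I\) with \(|S|\geq2\), let \(\rho_h^S\) be the representation \eqref{f_representation} of \(G_S\), composed with \(r_S\).

\begin{corollary}\label{cor_detection}
Let \(w,w'\) be words as in Lemma~\ref{lemma_normal_form}, with a colouring such that \(f_x,\ldots,f_x^7\in M_x\) for all \(x\). If \(w\not\sim w'\), then either \(r_x(w)\) and \(r_x(w')\) are non-conjugate in \(G_x\) for some \(x\), or \(w\) and \(w'\) have different traces in an exterior power of some \(\rho_h^S\).
\end{corollary}

\begin{proof}
Suppose that neither alternative holds. Let \(S\) be a component of the support of \(w\), and let \(x\in S\). If \(S=\{x\}\), then \(r_x(w)\neq1\), so \(r_x(w')\neq1\). Otherwise Proposition~\ref{prop_detection}(i), with both words equal to \(r_S(w)\), shows that \(\tr\rho_h^S(w')=\tr\rho_h^S(w)\) depends on \(h_x\). In both cases \(x\) occurs in \(w'\).

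By symmetry the two supports are equal, so we may number the factors so that \(w_i\) and \(w_i'\) have the same support \(S_i\). They are conjugate in \(G_{S_i}\), by assumption if \(|S_i|=1\) and by Proposition~\ref{prop_detection}(ii) otherwise. The groups \(G_{S_i}\) commute with each other, so \(w\sim w'\).
\end{proof}

\section{Traces of special groups}\label{sec_special}

A \emph{family} of a group \(G\) is a collection of representations \(\rho_h\colon G\to\mathrm U(n)\), indexed by the points of a connected real-analytic manifold, such that every \(\rho_h(g)\) is analytic in \(h\) and at least one \(\rho_h\) has finite image. The manifold may be a point. The \emph{character} of the family assigns to \(g\) the analytic function \(h\mapsto\tr\rho_h(g)\). Families are preserved by direct sums, tensor and exterior powers, duals, pullbacks, and induction from subgroups of finite index.

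\begin{lemma}\label{lemma_single}
Suppose that the characters of finitely many families jointly separate the conjugacy classes of a countable group \(G\). Then the character of a single family separates them, and so does the character of a single representation \(G\to\SU(n)\).
\end{lemma}

\begin{proof}
Replace each family \(\rho\) by the two families \(\rho\oplus\delta^{-1}\) and \(\delta^{-1}\oplus\delta^{-1}\oplus\delta^2\), where \(\delta:=\det\rho\). The trace of an element of \(\SU(3)\) determines its eigenvalues. So the second character determines \(\delta\), and the two together determine the character of \(\rho\). We may therefore assume that the given families \(\rho^1,\ldots,\rho^k\) have determinant one.

Choose a member of \(\rho^i\) with finite image, and let \(D_i\) be the finite set of differences of values of its character. Choose positive integers \(n_i\) such that \(\sum_in_id_i\neq0\) for every nonzero \((d_i)\in\prod_iD_i\). Form the family \(\bigoplus_i(\rho^i_{h_i})^{\oplus n_i}\) with independent parameters \(h_i\). If its character agrees on \(g\) and \(g'\), then
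\[
    \sum_in_i\bigl(\tr\rho^i_{h_i}(g)-\tr\rho^i_{h_i}(g')\bigr)=0\qquad\text{for all }h_1,\ldots,h_k.
\]
Each difference must be constant, so it lies in \(D_i\). By the choice of the \(n_i\), all of them vanish, and \(g\sim g'\).

For each non-conjugate pair, the parameters at which the two traces agree thus form the zero set of a nonzero analytic function. Such a set has measure zero, and countably many of them cannot cover the parameter manifold.
\end{proof}

\begin{lemma}\label{lemma_finite_vertex}
A graph product of finite groups has a family whose character separates its conjugacy classes.
\end{lemma}

\begin{proof}
Let \(M_x\) be the space of all functions on \(G_x\), and let \(f_x\colon G_x\to\Q\) be injective with \(f_x(1)=0\). This is a colouring for every pair of words. Use the standard inner products and restrict each \(h_x\) in \eqref{f_representation} to the unitary group. Then \(\rho^S_h\) is a family, because at \(h=1\) it factors through \(\prod_xG_x\). Unitary groups are Zariski dense in general linear groups, so two trace functions that differ for some \(h\) differ for some unitary \(h\). By Corollary~\ref{cor_detection}, the exterior powers of these families and the pullbacks of the irreducible representations of the \(G_x\) jointly separate the conjugacy classes. Apply Lemma~\ref{lemma_single}.
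\end{proof}

A \emph{right-angled Coxeter group} is a graph product of groups of order two. A conjugacy class can split in a subgroup of finite index, and restricted characters do not see this splitting. The next lemma deals with it by changing the ambient group.

\begin{lemma}\label{lemma_coxeter}
Let \(H\) be a subgroup of finite index in a right-angled Coxeter group \(W\). There are a subgroup \(K\subseteq H\) of finite index, a right-angled Coxeter group \(W'\), and a homomorphism \(\theta\colon K\to W'\) such that \(k,k'\in K\) are conjugate in \(K\) whenever \(\theta(k)\sim\theta(k')\) in \(W'\).
\end{lemma}

\begin{proof}
Identify \(I\) with the standard generators of \(W\). Let \(K_0\) be the normal core of \(H\), and put \(K:=\bigcap_{S\subseteq I}r_S^{-1}(K_0)\). This normal subgroup has finite index, lies in \(H\), and is preserved by every \(r_S\). A bar denotes images in \(\overline W:=W/K\). The \(r_S\) descend to retractions of \(\overline W\) onto the subgroups \(\overline W_S\), and the identity \(r_Sr_T=r_{S\cap T}\) gives
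\begin{equation}\label{f_intersection}
    \overline W_S\cap\overline W_T=\overline W_{S\cap T}.
\end{equation}
Let \(\st(x)\) consist of \(x\) and its neighbours, and set \(Z_x:=\overline W_{\st(x)}\). This subgroup centralizes \(\overline x\).

Let \(W'\) be the right-angled Coxeter group with one generator \([x,\alpha]\) for each \(x\in I\) and each coset \(\alpha Z_x\subseteq\overline W\), where \([x,\alpha]\) and \([y,\beta]\) are adjacent if \(x\) and \(y\) are. For \(\alpha\in\overline W\) and a word \(u=x_1\cdots x_L\), put
\[
    \theta(\alpha,u):=[x_1,\alpha]\,[x_2,\alpha\overline x_1]\cdots[x_L,\alpha\overline x_1\cdots\overline x_{L-1}].
\]
Since \([x,\alpha\overline y]=[x,\alpha]\) for \(y\in\st(x)\), this element is unchanged if we insert \(xx\) into \(u\) or interchange two consecutive commuting letters. It therefore depends only on the element \(u\in W\). Moreover, \(\theta(\alpha,uv)=\theta(\alpha,u)\theta(\alpha\overline u,v)\). Thus \(\theta(k):=\theta(1,k)\) defines a homomorphism \(K\to W'\).

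Let the generators of \(W'\) act on the right of the set \(W\) by
\[
    a\cdot[x,\alpha]:=
    \begin{cases}
        ax,&\overline a\in\alpha Z_x,\\
        a,&\text{otherwise}.
    \end{cases}
\]
The condition \(\overline a\in\alpha Z_x\) is unaffected if \(a\) is multiplied on the right by a letter of \(\st(x)\). Hence the relations of \(W'\) hold, and we obtain an action. It commutes with left multiplication by \(K\) and satisfies \(1\cdot\theta(k)=k\).

Suppose that \(\theta(k)\sim\theta(k')\). Let \(u=x_1\cdots x_L\) be a shortest word representing a \(W\)-conjugate of either \(k\) or \(k'\). By symmetry, we may assume that \(k'=bub^{-1}\) with \(b\in W\). Then \(u\in K\) and \(\theta(k')=\theta(1,b)\theta(\overline b,u)\theta(1,b)^{-1}\). So \(\theta(\overline b,u)=\omega^{-1}\theta(k)\omega\) for some \(\omega\in W'\). For \(a:=1\cdot\omega\), we obtain
\[
    a\cdot\theta(\overline b,u)=1\cdot\theta(k)\omega=k\cdot\omega=ka.
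\]
The left-hand side equals \(au_0\), where \(u_0\) is obtained from \(u\) by deleting the letters at which the point does not move. As \(u_0=a^{-1}ka\), minimality of \(L\) shows that no letter is deleted. Hence \(k=aua^{-1}\), and \(\gamma:=\overline b^{-1}\overline a\) satisfies
\[
    (\overline x_1\cdots\overline x_{i-1})^{-1}\,\gamma\,(\overline x_1\cdots\overline x_{i-1})\in Z_{x_i}\qquad(1\leq i\leq L).
\]
By induction on \(i\), the element \(\gamma\) lies in \(Z_{x_i}\) and commutes with \(\overline x_i\). By \eqref{f_intersection}, \(\gamma\in\overline W_T\), where \(T:=\bigcap_i\st(x_i)\), with \(T=I\) if \(L=0\). Thus \(a=k_0bc\) with \(k_0\in K\) and \(c\in W_T\). Since \(c\) commutes with \(u\), we conclude that \(k=k_0k'k_0^{-1}\).
\end{proof}

\begin{proposition}\label{prop_roots}
Every virtually compact special group \(G\) has a torsion-free normal subgroup \(N\) of finite index and finitely many families with the following property. If all their characters agree on \(g\) and \(g'\), then \(g'\) is conjugate to an element \(g''\in gN\) such that \((g'')^m=g^m\) for some \(m\geq1\).
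\end{proposition}

\begin{proof}
By \cite{HW08}, \(G\) has a normal subgroup \(N\) of finite index that is a retract of a subgroup of finite index in a right-angled Artin group; see also \cite[Section~2]{MZ16}. In particular, \(N\) is torsion-free. Every right-angled Artin group embeds with finite index in a right-angled Coxeter group \cite{DJ00}. So \(N\) is a retract of a subgroup \(H\) of finite index in a right-angled Coxeter group.

Take \(K\) and \(\theta\) from Lemma~\ref{lemma_coxeter}, and choose a normal subgroup \(N_1\) of finite index in \(G\) contained in \(N\cap K\). Lemma~\ref{lemma_finite_vertex} gives a separating family of \(W'\). Pull it back along \(\theta\) to a family \(\sigma\) of \(N_1\), with character \(\chi\). Two elements of \(N_1\) on which \(\chi\) agrees are conjugate in \(K\subseteq H\). Applying the retraction \(H\to N\) to a conjugating element gives
\begin{equation}\label{f_conjugate_in_N}
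    \chi(k)=\chi(k')\quad\Longrightarrow\quad k\text{ and }k'\text{ are conjugate in }N\qquad(k,k'\in N_1).
\end{equation}

Let \(q\in Q:=G/N_1\) have order \(m\), and let \(G_q\subseteq G\) be the preimage of \(\langle q\rangle\). The representation \(\Ind_{N_1}^{G_q}\sigma\) is an orthogonal sum of \(m\) subspaces permuted by \(G_q\). So \(G_q\) acts on their tensor product, which gives the tensor-induced family \(\sigma_q\). An element \(g\) with image \(q\) permutes the \(m\) factors cyclically, and hence \(\tr\sigma_q(g)=\chi(g^m)\). The required families are
\[
    \Ind_{G_q}^G\bigl(\psi\otimes\sigma_q^{\otimes j}\bigr),\qquad
    q\in Q,\quad\psi\in\operatorname{Hom}(\langle q\rangle,\C^\times),\quad0\leq j\leq|Q|.
\]
Fix a set \(\mathcal A\) of coset representatives for \(N_1\) in \(G\), with \(1\in\mathcal A\). For fixed \(q\) and \(j\), multiply the character of the displayed family by \(\psi(q)^{-1}\) and sum over \(\psi\). By the formula for induced characters, the value of this sum at \(g\in G\) is
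\begin{equation}\label{f_power_sums}
    \sum_{\substack{a\in\mathcal A\\ aga^{-1}N_1=q}}\chi(ag^ma^{-1})^j.
\end{equation}

Suppose that all the characters agree on \(g\) and \(g'\), and take \(q:=gN_1\). Analytic functions on a connected manifold form an integral domain of characteristic zero. By Newton's identities, the power sums \eqref{f_power_sums} for \(0\leq j\leq|Q|\) determine the multiset of functions \(\chi(ag^ma^{-1})\) occurring in them. The multiset for \(g\) contains \(\chi(g^m)\), so the multiset for \(g'\) does too. Thus \(g'\) has a conjugate \(g_1\in gN_1\) with \(\chi(g_1^m)=\chi(g^m)\). By \eqref{f_conjugate_in_N}, some \(N\)-conjugate \(g''\) of \(g_1\) satisfies \((g'')^m=g^m\). It lies in \(gN\) because \(N\) is normal.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lemma_single}, it suffices to find finitely many families that jointly separate the conjugacy classes. For graph products of finite groups, this is Lemma~\ref{lemma_finite_vertex}. For virtually compact special groups with unique roots, it follows at once from Proposition~\ref{prop_roots}.

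Let \(G\) be virtually compact special and word-hyperbolic. Then \(G\) has finitely many conjugacy classes of elements of finite order, and every element of infinite order generates a subgroup of finite index in its centralizer \cite[Chapter~III.\(\Gamma\), Theorem~3.2 and Corollary~3.10]{BH99}. Moreover, \(G\) is conjugacy separable \cite[Theorem~1.1]{MZ16}. Hence the classes of elements of finite order remain distinct in one finite quotient. Add the irreducible representations of this quotient to the families of Proposition~\ref{prop_roots}.

Suppose that all these characters agree on \(g\) and \(g'\). After conjugating \(g'\), we may assume that \(g'\in gN\) and \(z:=g^m=(g')^m\). If \(z\) has finite order, then so do \(g\) and \(g'\), and the finite quotient shows that \(g\sim g'\). Otherwise \(g\) and \(g'\) lie in the centralizer \(Z\) of \(z\), in which \(\langle z\rangle\) is central of some finite index \(k\). The transfer \(c\mapsto c^k\) is a homomorphism \(Z\to\langle z\rangle\cong\Z\). It takes the same value on \(g\) and \(g'\), since their \(m\)-th powers agree. Thus \((g^{-1}g')^k=1\). As \(g^{-1}g'\) lies in the torsion-free group \(N\), we get \(g=g'\).
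\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_examples}]
Right-angled Artin groups are compact special. They are bi-orderable \cite{DT92}, so they and their subgroups have unique roots. Right-angled Coxeter groups are graph products of finite groups. This gives~(i). The groups in~(ii) are virtually compact special by \cite[Theorem~1.1]{Ago13}. The groups in~(iii) are virtually compact special by \cite{BW12,Ago13} in the closed case and by \cite{Wis21} in the cusped case. They are torsion-free discrete subgroups of \(\operatorname{PSL}_2(\C)\), so centralizers of nontrivial elements are torsion-free abelian, and roots are unique.
\end{proof}

The remaining two proofs use the following observation.

\begin{lemma}\label{lemma_generic}
Let \(H\) be finitely generated and uniformly trace separable. There are a field \(\Bbbk=\Q(t_1,\ldots,t_s)\), a commutative subalgebra \(A\subseteq\operatorname{Mat}_D(\Bbbk)\), and a homomorphism \(\rho\colon H\to\GL_n(A)\subseteq\GL_{nD}(\Bbbk)\) whose \(A\)-valued trace separates conjugacy classes. In particular, \(\rho\) is injective.
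\end{lemma}

\begin{proof}
Adding trivial summands, we may assume that representations of one dimension \(n\) separate the conjugacy classes. Let \(R\) be the reduced coordinate ring of the affine \(\Q\)-scheme \(\operatorname{Hom}(H,\GL_n)\). Every \(n\)-dimensional complex representation is a specialization of the tautological representation \(H\to\GL_n(R)\), so the trace of the latter separates conjugacy classes. The ring \(R\) is reduced and finitely generated over \(\Q\), so it embeds in a finite product of finitely generated fields. After adjoining variables, we may assume that these are finite extensions of one field \(\Bbbk\) as in the statement. Let \(A\) be their product, in its regular representation over \(\Bbbk\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_graph_product}]
Each \(G_x\) is a retract of \(G_I\), so its distinct conjugacy classes remain distinct in \(G_I\). Hence the property passes from \(G_I\) to \(G_x\).

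Conversely, suppose that all vertex groups are uniformly trace separable. Lemma~\ref{lemma_generic} embeds \(G_x\) in some \(\GL_{d_x}(\Q(t_1,\ldots,t_s))\). Let \(w\not\sim w'\) be words as in Lemma~\ref{lemma_normal_form}, and let \(X_x\subseteq G_x\) be the finite set consisting of \(1\) and their syllables in \(G_x\). Since \(G_x\) is finitely generated, specialization at a suitable rational point gives a representation \(\sigma_x\colon G_x\to\GL_{d_x}(\Q)\) that is injective on \(X_x\). Some rational linear combination \(f_x\) of the entries of \(\sigma_x-1\) is also injective on \(X_x\). These functions form a colouring.

Let \(M_x\) be the space of polynomials of degree at most \(7\) in the entries of \(\sigma_x\). It is a function module containing \(f_x,\ldots,f_x^7\), and its dimension is at most \((d_x^2+1)^7\). So the dimensions of the \(\rho_h^S\) and of their exterior powers are bounded independently of \(w\) and \(w'\). In either alternative of Corollary~\ref{cor_detection}, a character of bounded degree separates \(w\) from \(w'\).
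\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_polynomial}]
We follow the reduction argument of \cite{LLM17}. By Theorems~\ref{thm_main} and~\ref{thm_graph_product}, Lemma~\ref{lemma_generic} applies to \(G\). Let \(\Theta\in\Z[t_1,\ldots,t_s]\) be a common denominator for the entries of the images of the generators and their inverses. If \(g\not\sim g'\) have length at most \(\ell\), then \(\Theta^\ell(\tr\rho(g)-\tr\rho(g'))\) is a nonzero \(D\times D\) matrix over \(\Z[t_1,\ldots,t_s]\). Let \(P\) be a nonzero entry. The polynomial \(P\Theta\) has degree \(O(\ell)\) and coefficients of size \(e^{O(\ell)}\).

By Chebyshev's estimates, there is a prime \(p=O(\ell)\) with \(p>\deg(P\Theta)\) and \(P\Theta\not\equiv0\pmod p\). Then \(P\Theta\) is nonzero at some point of \(\mathbb F_p^s\). Evaluation at this point gives a homomorphism \(G\to\GL_n(A_0)\), where \(A_0\subseteq\operatorname{Mat}_D(\mathbb F_p)\) is the commutative ring generated by the reduced blocks. The images of \(g\) and \(g'\) have different traces, so they are not conjugate. The image of \(G\) has order at most \(p^{n^2D^2}=O(\ell^{n^2D^2})\).
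\end{proof}

Finally, we return to cocenters. For the groups of Theorem~\ref{thm_main}, the tensor powers of one representation provide all the trace functionals needed in the trace-RFD condition. The required power depends only on the number of terms, and not on their lengths.

\begin{proposition}
Let \(G\) and \(\rho\) be as in Theorem~\ref{thm_main}. If a nonzero element \(\xi\in\C[G]_\natural\) is supported on \(k\) conjugacy classes, then \(\tr\rho^{\otimes j}(\xi)\neq0\) for some \(0\leq j<k\).
\end{proposition}

\begin{proof}
Represent \(\xi\) by \(\sum_{i=1}^kc_ig_i\) with pairwise non-conjugate \(g_i\). Then \(\tr\rho^{\otimes j}(\xi)=\sum_ic_i(\tr\rho(g_i))^j\). The numbers \(\tr\rho(g_i)\) are distinct, so their Vandermonde matrix is invertible.
\end{proof}

\end{document}
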